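\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\op}{\boldsymbol\rho}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\init}{\mathrm{in}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{\textit{Step #1.}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\title[Uniform in Time Limit from Hartree to Vlasov Equation]{Uniform in Time Semiclassical Limit from Hartree to Vlasov Equation for Large Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a class of repulsive interactions, solutions of the Hartree equation disperse at the rate of the free flow, uniformly in the Planck constant and \textbf{without any smallness or symmetry assumption} on the initial data. The class contains the screened Coulomb potential in dimension $3$ and the Coulomb potential in dimension $4$. We deduce that the semiclassical limit to the Vlasov equation holds in trace norm at the rate $\hbar$, uniformly for $t\in[0,\infty)$, and that the scattering states converge at the same rate. The main tool is a quantum version of Serre's compensated integrability inequality. It also propagates velocity moments, uniformly in $\hbar$, for a wide range of singular potentials in every dimension $d\geq3$.
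\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Classical particles that interact through their mean field are described by a density $f(t,x,\xi)\geq0$ on $\R^d\times\R^d$ which solves
\begin{equation}\label{Vlasov}\tag{Vlasov}
\partial_tf+\xi\cdot\nabla_xf+E\cdot\nabla_\xi f=0,\qquad E=-\nabla K*\rho_f .
\end{equation}
Here $K$ is the pair potential and $\rho_f=\int f\dd\xi$. For quantum particles, $f$ is replaced by a nonnegative operator $\op$ of trace one on $L^2(\R^d)$, which solves
\begin{equation}\label{Hartree}\tag{Hartree}
i\hbar\,\partial_t\op=[H,\op],\qquad H=\tfrac12|\opp|^2+V,\qquad V=K*\rho ,
\end{equation}
where $\opp=-i\hbar\nabla$ and $\rho(x)$ is the diagonal of the kernel of $\op$.

The passage from the second equation to the first as $\hbar\to0$ was obtained by compactness by Lions and Paul \cite{LP} and by Markowich and Mauser \cite{MM}. Rates of convergence are known for Lipschitz forces \cite{GP} and for singular forces, including the Coulomb force in dimension $3$ \cite{La19,LS}. The constants in these estimates grow with time.

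Long time estimates that are uniform in $\hbar$ are harder, because the potential enters the equation with a factor $1/\hbar$. For $K=\pm|x|^{-a}$ and $d=3$, velocity moments were propagated globally when $a\leq4/5$ \cite{La19,CLS}. Our starting point is the work of Lafleche \cite{La21}. For short range potentials, such as the Yukawa potential, he proved that the Eulerian moments $\Tr(|x-t\opp|^n\op)$ stay bounded uniformly in $t$ and $\hbar$ if the initial space moments are small. From this he obtained a semiclassical estimate valid at all times, with a rate that deteriorates as $t\to\infty$. Hadama and Hong \cite{HH} later proved uniform dispersion and weak convergence of the scattering states for small data; see \cite{St} for strong topologies, and \cite{Sm,BGLN} for uniform in time limits near homogeneous states. All these long time results are perturbative. At fixed $\hbar$, large data scattering is known for a class of repulsive potentials \cite{GV00}, but the Strichartz estimates used there degenerate as $\hbar\to0$.

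For the \ref{Vlasov} equation, decay at the rate of the free flow is known for small data \cite{BD,Pa,IRW}, and weaker decay is known for large data \cite{IR,Pe}. The large data problem is discussed by Pankavich \cite{Pa}. Serre's compensated integrability \cite{Se18,Se19} has recently been used to propagate classical moments \cite{Wa}, and Katriadakis \cite{Ka} has proved global well-posedness for the repulsive Vlasov--Poisson system in dimension $4$ and for Vlasov--Riesz equations.

In this paper we remove the smallness assumption of \cite{La21} for repulsive potentials that decay at least like $|x|^{-2}$, and we make the semiclassical estimate uniform in time. To do so we extend Serre's inequality to the Schr\"odinger equation. The obstacle is that the quantum momentum flux is not a positive tensor. We show that its non-positive part becomes coercive when it is tested against a Brenier map that transports the density itself.

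\subsection{Main results}

Let $d\geq3$, $\hbar\in(0,1]$ and $h=2\pi\hbar$. As in \cite{La21}, we set $\|\op\|_{\mathcal L^\infty}=h^{-d}\|\op\|_{L^2\to L^2}$ and
\[
L_n=\Tr(|x-t\opp|^n\op),\qquad M_n=\Tr(|\opp|^n\op),\qquad N_n=\Tr(|x|^n\op).
\]
We write $\wt t=\sqrt{1+t^2}$ and $r'$ for the conjugate exponent of $r$. A density operator is called \emph{regular} if $M_n$ and $N_n$ are finite for all $n$. This assumption is only qualitative: our constants depend on the moments listed in each statement and on no others.

The potential $K$ is always real, even and $C^1$ outside the origin, with
\begin{equation}\label{K}
|K(x)|+|x|\,|\nabla K(x)|\leq\kappa\,|x|^{-a}.
\end{equation}
The admissible exponents are limited by
\begin{equation}\label{ad}
a_d:=\inf_{k\geq2}b_d(k)-1,\qquad
b_d(k):=\frac d{k+d}\Big(k+3-\frac{3d\,(k-2)}{(d+1)(2k+d)}\Big).
\end{equation}
We check in Remark~\ref{rem:ad} that
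\[
a_3=1.7999\ldots,\qquad a_4=2.2905\ldots,\qquad a_d=\frac{4d-2}{d+2}\quad\text{for }d\geq5 .
\]

Our first theorem is the dispersion estimate for large data.

\begin{theorem}\label{th:disp}
Assume that $K$ is radial and nonincreasing, that \eqref{K} holds for some $a\in(2-\frac1{d+1},a_d)$, and that
\begin{equation}\label{K1}
2K(x)+x\cdot\nabla K(x)\leq\kappa\,|x|^{-a_1}\qquad\text{for some }a_1\in\big(2,\tfrac{4d}{d+2}\big).
\end{equation}
Let $\op^\init$ be regular with $\|\op^\init\|_{\mathcal L^\infty}\leq\Lambda$. Then the solution of the \ref{Hartree} equation is global. For every even $n\geq2$, all $t\geq0$ and all $r\in[1,1+\frac nd]$,
\[
L_n(t)+M_n(t)\leq C,\qquad \|\rho(t)\|_{L^r}\leq C\,\wt t^{-d/r'},
\]
where $C$ depends only on $d,a,a_1,\kappa,\Lambda,n$ and an upper bound for $M_n(0)+N_n(0)$. Moreover, the limit
\[
\op^+=\lim_{t\to\infty}e^{it|\opp|^2/2\hbar}\,\op(t)\,e^{-it|\opp|^2/2\hbar}
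\]
exists in trace norm.
\end{theorem}

\begin{remark}\label{rem:ex}
The theorem applies to the following potentials:
\begin{itemize}
\item in dimension $3$, the Yukawa potential $e^{-|x|/\lambda_D}/|x|$, and $|x|^{-1}\wt x^{-\sigma}$ for $\sigma\geq1$;
\item in dimension $4$, the Coulomb potential $|x|^{-2}$;
\item in dimension $d\geq5$, the potentials $|x|^{-a}$ with $2\leq a<\frac{4d-2}{d+2}$.
\end{itemize}
The decay rate is optimal, since half of the mass stays in a ball of radius $C\wt t$.
\end{remark}

On bounded time intervals, we need neither radial symmetry nor fast decay.

\begin{theorem}\label{th:mom}
Assume \eqref{K} with $0<a<a_d$, and assume that $a<2$ or $K\geq0$. Let $\op^\init$ be regular with $\|\op^\init\|_{\mathcal L^\infty}\leq\Lambda$. Then the solution of the \ref{Hartree} equation is global, and for all real $n\geq2$ and $T>0$,
\[
\sup_{0\leq t\leq T}M_n(t)\leq C,
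\]
where $C$ depends only on $d,a,\kappa,\Lambda,n,T$ and an upper bound for $M_n(0)$.
\end{theorem}

\begin{remark}
This contains all the powers $\pm|x|^{-a}$ treated in \cite{La21} under a smallness condition. For $d\geq4$ it contains the whole range $a<2$, with either sign. For comparison, the kinetic energy controls the potential energy up to $a=\frac{4d}{d+2}$. We do not claim that $a_d$ is optimal.
\end{remark}

For the classical equation, we also require the singularity to be no stronger than the Coulomb one: $K$ is $C^2$ outside the origin and
\begin{equation}\label{K0}
|\nabla K(x)|+|x|\,|\nabla^2K(x)|\leq\kappa\,|x|^{-a_0-1}\qquad\text{for some }a_0\in[1,d-2].
\end{equation}
All the potentials in Remark~\ref{rem:ex} satisfy this condition.

\begin{prop}\label{prop:vlasov}
Let $K$ satisfy \eqref{K0} and the hypotheses of Theorem~\ref{th:disp}, and let $f^\init\in C_c^\infty(\R^{2d})$ be a probability density. Then the \ref{Vlasov} equation has a unique global smooth solution. It satisfies $\|\rho_f(t)\|_{L^\infty}\leq C\wt t^{-d}$, and $f(t,x+t\xi,\xi)$ converges in $C_c^\infty(\R^{2d})$ to a function $f^+$ as $t\to\infty$.
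\end{prop}

We claim no novelty for the global existence in this proposition; see \cite{Ka}. Our last statement uses the Weyl quantization $\Op(f)$, which is the operator with kernel $\int f(\frac{x+y}2,\xi)\,e^{i\xi\cdot(x-y)/\hbar}\dd\xi$.

\begin{theorem}\label{th:limit}
Let $K$ and $f$ be as in Proposition~\ref{prop:vlasov}, let $\op$ be as in Theorem~\ref{th:disp}, and fix an even $n\geq d$. Then
\[
\sup_{t\geq0}\Tr|\op(t)-\Op(f(t))|+\Tr|\op^+-\Op(f^+)|
\leq C\big(\Tr|\op^\init-\Op(f^\init)|+\hbar\big),
\]
where $C$ depends only on $d,K,f^\init,\Lambda,n$ and an upper bound for $M_n(0)+N_n(0)$.
\end{theorem}

\begin{remark}
The right-hand side is $O(\hbar)$ when $\op^\init$ is the superposition of coherent states with weight $f^\init$ (see Section~\ref{sec:limit}). For such data, the limits $\hbar\to0$ and $t\to\infty$ commute.
\end{remark}

\begin{remark}
Condition \eqref{K1} forces $K=O(|x|^{-2})$ at infinity. Theorems~\ref{th:disp} and~\ref{th:limit} therefore say nothing about slower tails, and in particular about the unscreened Coulomb potential in dimension $3$. Only Theorem~\ref{th:mom} applies to these.
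\end{remark}

\section{Free Transport}

We write $A\lesssim B$ for $A\leq CB$ with $C$ independent of $\hbar$ and of time.

It is convenient to represent operators by vector valued functions. Let $\mathfrak h$ be a separable Hilbert space. A function $\psi\in L^2(\R^d;\mathfrak h)$ defines an operator $\op_\psi\geq0$ by $\langle\varphi,\op_\psi\varphi\rangle=|\int\bar\varphi\,\psi|^2$. Its spatial density is $\rho=|\psi|^2$. The operator $\op=\sum_j\lambda_j|\psi_j\rangle\langle\psi_j|$ corresponds to $\psi=(\sqrt{\lambda_j}\psi_j)_j$. It is regular if and only if $\psi$ is a Schwartz function, and the \ref{Hartree} equation becomes $i\hbar\,\partial_t\psi=H\psi$.

We call $\psi$ \emph{$\Lambda$-bounded} if $\|\op_\psi\|_{\mathcal L^\infty}\leq\Lambda$. This property is preserved when a contraction of $L^2(\R^d)$ is applied to $\psi$. For $\Lambda$-bounded $\psi$, the magnetic Lieb--Thirring inequality \cite{LSe,Fr} states that
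\begin{equation}\label{LT}
\int|\psi|^{2+\frac4d}\leq C_d\,\Lambda^{\frac2d}\int|(\opp-v)\psi|^2
\qquad\text{for all }v\in L^2_{\mathrm{loc}}(\R^d;\R^d).
\end{equation}
For even $n$ we also have, by \cite[Theorem~6]{La19},
\begin{equation}\label{LTn}
\int\rho^{1+\frac nd}\leq C_{d,n}\,\Lambda^{\frac nd}M_n .
\end{equation}
When $\int\rho=1$ and $0<c\leq\frac{4d}{d+2}$, the Hardy--Littlewood--Sobolev inequality and interpolation then give
\begin{equation}\label{HLS}
\iint\frac{\rho(x)\rho(y)}{|x-y|^c}\dd x\dd y\lesssim\|\rho\|^2_{L^{2d/(2d-c)}}\lesssim M_2^{c/2}.
\end{equation}

Since $K\in L^1+L^\infty$, the map $\psi\mapsto(K*|\psi|^2)\psi$ is locally Lipschitz on $H^m$ for integers $m>d/2$, and it satisfies the usual tame estimates. A regular datum thus has a unique maximal regular solution, which can be continued as long as $M_{2m}$ stays bounded. The trace, the $\mathcal L^\infty$ norm and the energy $M_2+\iint K(x-y)\rho(x)\rho(y)$ are conserved.

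For $n=2m$, $|\alpha|+|\beta|\leq m$ and $\|\psi\|_{L^2}=1$, we have
$\|x^\alpha\opp^\beta\psi\|_{L^2}^2\lesssim1+N_n+M_n$.
Indeed, the dilation by $\sqrt\hbar$ reduces this to the standard inequality $\|x^\alpha\partial^\beta u\|\lesssim\||x|^ju\|+\||\nabla|^ju\|$ with $j=|\alpha|+|\beta|$. Together with the continuity equation, it yields for $|c_1|,|c_2|\leq1$
\begin{equation}\label{mixed}
\Tr(|c_1x+c_2\opp|^n\op)\lesssim1+N_n+M_n,\qquad
\frac{\mathrm d}{\mathrm dt}\int\wt x^n\rho\lesssim1+N_n+M_n .
\end{equation}

We bring infinite time to a finite time with the classical lens transform (see \cite{GV80,DR} for the associated identities). Set
\[
\lambda=1+t,\qquad s=\frac t{1+t}\in[0,1),\qquad\text{so that }\lambda=\frac1{1-s},
\]
and define $\tilde\psi$ and $\tilde f$ by
\begin{align*}
\psi(t,x)&=(\mathcal U_t\tilde\psi(s))(x):=\lambda^{-d/2}\,e^{i|x|^2/(2\hbar\lambda)}\,\tilde\psi(s,x/\lambda),\\
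\tilde f(s,x,\xi)&=f(t,\lambda x,x+\xi/\lambda).
\end{align*}
A direct computation shows that $\tilde\psi$ and $\tilde f$ solve the \ref{Hartree} and \ref{Vlasov} equations in the time $s$, with the potential
\begin{equation}\label{Ks}
K_s(x)=\lambda^2K(\lambda x),\qquad |K_s|+|x|\,|\nabla K_s|\leq\kappa\,\lambda^{2-a}|x|^{-a}.
\end{equation}
The map $\mathcal U_t$ is unitary, $\mathcal U_t\Op(\tilde f)\,\mathcal U_t^*=\Op(f)$, and
\begin{gather}
\mathcal U_t^*\,\opp\,\mathcal U_t=x+(1-s)\opp,\qquad
\mathcal U_t^*(x-t\opp)\,\mathcal U_t=x-s\opp,\label{lens1}\\
e^{it|\opp|^2/2\hbar}\,\mathcal U_t=\mathcal U_0\,e^{is|\opp|^2/2\hbar}.\label{lens2}
\end{gather}
Quantities associated with $\tilde\psi$ or $\tilde f$ carry a tilde.

\section{Compensated Integrability}

The next estimate is linear, and it involves the potential only through the total impulse $\iint\rho|\nabla V|$. We set
\[
r_*=\frac{d+4}{d+1},\qquad\text{so that }r_*'=\frac{d+4}3 .
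\]

\begin{theorem}\label{th:CI}
Let $I$ be a compact interval, and let $V$ be a real continuous function on $I\times\R^d$ whose $x$-derivatives of all orders are bounded. Let $\psi\in C^1(I;\mathcal S(\R^d;\mathfrak h))$ be $\Lambda$-bounded at each time, and let $F$ be defined by
\[
i\hbar\,\partial_t\psi=\big(\tfrac12|\opp|^2+V\big)\psi+F .
\]
With $\rho=|\psi|^2$, $m=\sup_I\|\psi\|_{L^2}^2$ and integrals taken over $I\times\R^d$, set
\begin{align*}
\Xi_0&=m+\frac1\hbar\iint|\psi||F|,\\
\Xi_1&=\sup_I\|\psi\|_{L^2}\|\opp\psi\|_{L^2}+\iint\rho\,|\nabla V|+\frac1\hbar\iint\big(|\opp\psi||F|+|\psi||\opp F|\big).
\end{align*}
Then, for every $\ell>0$,
\begin{equation}\label{CI}
\iint\rho^{r_*}\leq C_d\,\Lambda^{\frac2{d+1}}\Big(\frac{m|I|}\ell\Big)^{\frac1{d+1}}(\ell\,\Xi_0+\Xi_1).
\end{equation}
If $V=K*\rho$, where $K$ is radial, nonincreasing and satisfies \eqref{K} with $a<d-1$, then the term $\iint\rho|\nabla V|$ can be omitted from $\Xi_1$.
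\end{theorem}

Testing the conservation laws against a Brenier map is Serre's idea \cite{Se18}. Step 3 below differentiates the Monge--Amp\`ere equation twice, as in the regularity estimates of Caffarelli \cite{C00} and Kolesnikov \cite{Ko}. Step 4 is a continuous form of the IMS localization.

We use Caffarelli's contraction theorem \cite{C00} in the following form, which is \cite[Theorem~1]{FGP} up to dilations. \emph{Let $\mu=e^{u(z)-c_1|z|^2}\dd z$ and $\nu=e^{-W(y)}\dd y$ be probability measures, where $c_1>0$, $u$ is finite and convex, and $W-c_2|y|^2$ is convex with values in $\R\cup\{+\infty\}$ for some $c_2>0$. If $\mu$ has a finite second moment and $\nu$ has compact support, then there is a convex function $\theta$ with Lipschitz gradient such that $\nabla\theta$ pushes $\mu$ forward to $\nu$.}

\begin{proof}
We may assume that $\psi\neq0$. We write $z=(t,x)$ and $\nabla=\nabla_z$. Greek indices run over $0,\dots,d$, Latin indices run over $1,\dots,d$, and repeated indices are summed. Subscripts on $\theta$ and $W$ denote derivatives.

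\step{1. Balance laws}
Extend $\psi$ by zero outside $I$, and set $j=\operatorname{Re}\langle\psi,\opp\psi\rangle$ and $T_{kl}=\operatorname{Re}\langle\opp_k\psi,\opp_l\psi\rangle$. Then
\begin{equation}\label{balance}
\partial_t\rho+\partial_kj_k=\sigma_0,\qquad
\partial_tj_k+\partial_l\Big(T_{kl}-\frac{\hbar^2}4\partial_k\partial_l\rho\Big)=\sigma_k .
\end{equation}
In the interior of $I$,
\[
\sigma_0=\frac2\hbar\operatorname{Im}\langle\psi,F\rangle,\qquad
\sigma_k=-\rho\,\partial_kV+\operatorname{Re}\Big\langle\frac F{i\hbar},\opp_k\psi\Big\rangle+\operatorname{Re}\Big\langle\psi,\frac{\opp_kF}{i\hbar}\Big\rangle .
\]
At the endpoints of $I$, the measures $\sigma_0$ and $\sigma=(\sigma_k)$ contain the jumps of $\rho$ and $j$. Their total variations are therefore at most $C\Xi_0$ and $C\Xi_1$.

Let $G_\eps$ be the centered Gaussian on $\R^{1+d}$ of covariance $\eps^2\,\mathrm{Id}$. Replace $\psi(z)$ by the function $z'\mapsto G_\eps(z')^{1/2}\psi(z-z')$, viewed as an element of $L^2(\R^{1+d};\mathfrak h)$. This replaces $\rho,j,T,\sigma_0,\sigma$ by their convolutions with $G_\eps$. The new $\psi$ is still $\Lambda$-bounded at each time, because its operator is an average of translates of the old ones. By Fatou's lemma, it suffices to bound $\int\rho^{r_*}\dd z$ for the new density.

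From now on, $\rho$ is smooth and positive, and $\bar m:=\int\rho\dd z\leq m|I|$. The function $\log\rho+|z|^2/(2\eps^2)$ is convex, since it is the logarithm of a Laplace transform. The functions $\rho,j,T$ and all their derivatives are integrable.

\step{2. The multiplier}
For $y\in\R^{1+d}$, let $\omega(y)=y_0^2/\ell^2+y_1^2+\dots+y_d^2$ and $\mathcal O=\{\omega<1\}$. Define a probability density by
\[
e^{-W}=c_d\,\ell^{-1}(1-\omega)_+^2 .
\]
The function $W$ is smooth and uniformly convex in $\mathcal O$. Since $e^{-W/2}$ is concave in $\mathcal O$, we have
\begin{equation}\label{barrier}
\nabla W\otimes\nabla W\leq2\,\nabla^2W .
\end{equation}
The contraction theorem gives a convex $\theta$, with bounded Hessian, such that $\nabla\theta$ pushes $\rho/\bar m$ forward to $e^{-W}$. Hence $|\partial_t\theta|\leq\ell$ and $|\nabla_x\theta|\leq1$, and by \cite{Mc}, almost everywhere,
\begin{equation}\label{MA}
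\det\nabla^2\theta=\frac{\rho\,e^{W(\nabla\theta)}}{\bar m}\geq\frac{\ell\,\rho}{c_d\,m|I|}.
\end{equation}

As $\nabla^2\theta$ is bounded, \eqref{MA} shows that $\theta$ is locally uniformly convex. So $\nabla\theta$ is injective, hence open, and it takes its values in $\mathcal O$. The right-hand side of the equation in \eqref{MA} is then positive and locally Lipschitz. Caffarelli's interior $C^{2,\alpha}$ estimate \cite{C90} and Schauder theory give $\theta\in C^\infty$. The Legendre transform of $\theta$ is finite on a dense subset of $\mathcal O$, hence locally Lipschitz in $\mathcal O$. It follows that preimages under $\nabla\theta$ of compact subsets of $\mathcal O$ are compact.

Let $A=\nabla_x^2\theta$. We test \eqref{balance} against $\nabla\theta$ and obtain
\begin{equation}\label{virial}
\int\Big(\rho\,\theta_{00}+2j_k\theta_{0k}+T:A-\frac{\hbar^2}4\nabla_x^2\rho:A\Big)
=-\int\sigma_\alpha\theta_\alpha\leq C\,\Xi,
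\end{equation}
where $\Xi:=\ell\,\Xi_0+\Xi_1$. Suppose that $V=K*\rho$ with $K$ radial and nonincreasing. In terms of the original density and of the convex function $\theta^\eps=G_\eps*\theta$, the potential contributes to $-\int\sigma_\alpha\theta_\alpha$ the amount
\[
\frac12\int_I\iint\nabla K(x-y)\cdot\big(\nabla_x\theta^\eps(t,x)-\nabla_x\theta^\eps(t,y)\big)\,\rho(t,x)\rho(t,y)\leq0 .
\]
So this term can be dropped, which accounts for the last assertion of the theorem.

We now complete the square in \eqref{virial}. Set
\begin{gather*}
v=-A^{-1}\nabla_x\partial_t\theta,\qquad \mathsf s=\theta_{00}-v\cdot Av=\frac{\det\nabla^2\theta}{\det A}>0,\\
\mathcal K=|A^{1/2}(\opp-v)\psi|^2,\qquad \mathcal F=\frac{\hbar^2}{4\rho}\,|A^{1/2}\nabla_x\rho|^2 .
\end{gather*}
The first three terms in \eqref{virial} add up to $\rho\,\mathsf s+\mathcal K$, so that
\begin{equation}\label{virial2}
\int\Big(\rho\,\mathsf s+\mathcal K-\mathcal F-\frac{\hbar^2}4\,\rho\,A:\nabla_x^2\log\rho\Big)\leq C\,\Xi .
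\end{equation}
Since $\frac\hbar2\nabla_x\rho=\operatorname{Re}\langle\psi,i(\opp-v)\psi\rangle$, we have $\mathcal F\leq\mathcal K$. In particular, each term in \eqref{virial2} is integrable.

\step{3. The sign of the quantum term}
Let $(\theta^{\alpha\beta})$ be the inverse of $\nabla^2\theta$, and evaluate the derivatives of $W$ at $\nabla\theta$. The cofactor matrix of $\nabla^2\theta$ is divergence free, so \eqref{MA} gives
\[
\mathsf Lu:=\theta^{\alpha\beta}\partial_\alpha\partial_\beta u-W_\alpha\partial_\alpha u
=\rho^{-1}\partial_\alpha\big(\rho\,\theta^{\alpha\beta}\partial_\beta u\big).
\]
Define
\[
B_k=(\nabla^2\theta)^{-1/2}(\partial_k\nabla^2\theta)(\nabla^2\theta)^{-1/2},\qquad
\Gamma_{kl}=\operatorname{tr}(B_kB_l)+W_{\alpha\beta}\theta_{\alpha k}\theta_{\beta l}.
\]
The matrix $\Gamma$ is nonnegative. Differentiating the logarithm of \eqref{MA} once and twice, we find
\begin{equation}\label{diffMA}
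\partial_k\log\rho=\operatorname{tr}B_k-W_\alpha\theta_{\alpha k},\qquad
\mathsf L\theta_{kl}=\partial_k\partial_l\log\rho+\Gamma_{kl}.
\end{equation}
For $u=\frac12|A|^2=\frac12\theta_{kl}\theta_{kl}$, the second identity yields
\[
\mathsf Lu=A:\nabla_x^2\log\rho+A:\Gamma+\mathcal D,\qquad
\mathcal D:=\theta^{\alpha\beta}\theta_{\alpha kl}\theta_{\beta kl}\geq0 .
\]
By the Cauchy--Schwarz inequality, $\theta^{\alpha\beta}\partial_\alpha u\,\partial_\beta u\leq|A|^2\mathcal D$.

Let $\eta_\delta=\min\big(1,(\frac{1-\omega}\delta-1)_+\big)$ and $\eta=\eta_\delta\circ\nabla\theta$. This function is Lipschitz and compactly supported, and it increases to $1$ as $\delta\to0$. We have
\[
\int\rho\,\eta^2\,\mathsf Lu=-2\int\rho\,\eta\,\theta^{\alpha\beta}\partial_\alpha\eta\,\partial_\beta u
\leq\int\rho\,\eta^2\mathcal D+\int\rho\,|A|^2\,\theta^{\alpha\beta}\partial_\alpha\eta\,\partial_\beta\eta .
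\]
By the chain rule, the last integral is at most $C\bar m\|\nabla^2\theta\|_{L^\infty}^3\int|\nabla\eta_\delta|^2e^{-W}$. This is $O(\delta)$, because $e^{-W}$ vanishes to second order on $\partial\mathcal O$. Letting $\delta\to0$, we obtain
\begin{equation}\label{bohm}
\int\mathcal Q\leq-\frac{\hbar^2}4\int\rho\,A:\nabla_x^2\log\rho,\qquad\text{where }\mathcal Q:=\frac{\hbar^2}4\,\rho\,A:\Gamma\geq0 .
\end{equation}

For $\xi\in\R^d$, the first identity in \eqref{diffMA} and \eqref{barrier} give
$(\xi\cdot\nabla_x\log\rho)^2\leq2(d+1)\,\xi\cdot\Gamma\xi$.
Hence $\mathcal F\leq2(d+1)\mathcal Q$. By \eqref{virial2} and \eqref{bohm}, the integrals of the three nonnegative functions $\rho\,\mathsf s$, $\mathcal K-\mathcal F$ and $\mathcal Q$ are at most $C\,\Xi$. Therefore
\begin{equation}\label{coercive}
\int(\rho\,\mathsf s+\mathcal K+\mathcal Q)\leq C\,\Xi .
\end{equation}

\step{4. A Lieb--Thirring inequality in the metric $A$}
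We claim that, at each time,
\begin{equation}\label{LTA}
\int(\det A)^{\frac1d}\rho^{1+\frac2d}\dd x\leq C\Lambda^{\frac2d}\int(\mathcal K+\mathcal Q)\dd x .
\end{equation}
Let $\zeta$ be a smooth function on symmetric matrices, with $0\leq\zeta\leq1$ and $\zeta(\mathrm{Id})=1$, supported in $\{\frac12\leq S\leq2\}$. For $g\in GL_d(\R)$, set $\zeta_g(x)=\zeta(g^\top A(x)g)$, and let $\mathrm dg$ be the Haar measure. By the substitution $g\mapsto A(x)^{-1/2}g$, the integrals $\int\zeta_g(x)^r\dd g$ for $r>0$ are positive constants independent of $x$. The same is true of the measure of the set $\{g:\frac12\leq g^\top A(x)g\leq2\}$. On this set, for $\xi\in\R^d$,
\[
|g^{-1}\xi|^2\leq2\,|A^{1/2}\xi|^2,\qquad
\det A\leq2^d|\det g|^{-2},\qquad
|\xi_k\partial_k\zeta_g|\leq C\,|A^{-1/2}(\xi_k\partial_kA)A^{-1/2}| .
\]
Let $\iota:\R^d\to\R^{1+d}$ be the inclusion of the space variables. The map $O=(\nabla^2\theta)^{1/2}\iota A^{-1/2}$ is an isometry, and $A^{-1/2}(\partial_kA)A^{-1/2}=O^\top B_kO$. So $|\xi_k\partial_k\zeta_g|^2\leq C\,\xi\cdot\Gamma\xi$. Summing over the columns $\xi$ of $A^{1/2}$ and integrating in $g$, we get
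\[
\int|A^{1/2}\nabla_x\zeta_g|^2\dd g\leq C\,A:\Gamma .
\]
Now apply \eqref{LT} to the $\Lambda$-bounded function $\zeta_g\psi$, after the unitary change of variables $x'=g^\top x$. This gives
\begin{align*}
|\det g|^{-\frac2d}\int(\zeta_g^2\rho)^{1+\frac2d}\dd x
&\leq C\Lambda^{\frac2d}\int|g^{-1}(\opp-v)(\zeta_g\psi)|^2\dd x\\
&\leq C\Lambda^{\frac2d}\int\big(\zeta_g^2\,\mathcal K+\hbar^2\rho\,|A^{1/2}\nabla_x\zeta_g|^2\big)\dd x .
\end{align*}
Integration in $g$ proves \eqref{LTA}.

\step{5. Conclusion}
The weighted arithmetic-geometric mean inequality and the identity $\mathsf s\det A=\det\nabla^2\theta$ give
\[
\rho\,\mathsf s+\Lambda^{-\frac2d}(\det A)^{\frac1d}\rho^{1+\frac2d}
\geq\Lambda^{-\frac2{d+1}}(\det\nabla^2\theta)^{\frac1{d+1}}\rho^{\frac{d+3}{d+1}} .
\]
By \eqref{coercive} and \eqref{LTA}, the integral of the left-hand side is at most $C\,\Xi$. Inserting the lower bound \eqref{MA} in the right-hand side pro duces \eqref{CI}.
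\end{proof}

\section{Propagation of moments}

\subsection{Short time estimate}

Let $\psi$ be a regular $\Lambda$-bounded solution of mass one on $J=[t_0,t_1]$. We allow the potential $K_t$ to depend on time, in order to include \eqref{Ks}. Fix $b$ and $w$ with
\begin{equation}\label{b}
\frac{3d}{d+1}\leq b<a_d+1,\qquad w(x)=1+|x|^{-b}.
\end{equation}
We assume that $J$ is a finite union of intervals $I_j$ of length at most $1$, and that $|\nabla K_t|\leq\kappa_jw$ for $t\in I_j$. We set
\[
\eps(J)=\sum_j\kappa_j\,|I_j|^{\frac1{d+1}}.
\]

\begin{prop}[Short time estimate]\label{prop:short}
There is $\eps_0\in(0,1]$, depending only on $d,b,\Lambda$ and an upper bound for $M_2(t_0)$, with the following property. If $\eps(J)\leq\eps_0$, then for every real $n\geq2$, $\sup_JM_n$ is bounded in terms of $d,b,\Lambda,n$ and an upper bound for $M_n(t_0)$.
\end{prop}

\begin{remark}\label{rem:ad}
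From \eqref{ad},
\[
b_3(k)=3-\frac{27(k-2)}{4(2k+3)(k+3)},\qquad b_4(k)=4-\frac{4(11k-2)}{5(k+2)(k+4)} .
\]
Minimizing in $k$ gives $a_3=2-\frac{27}{4(17+2\sqrt{70})}$ and $a_4=3-\frac{484}{5(70+2\sqrt{1104})}$. For $k>2$, the inequality $b_d(k)\geq b_d(2)=\frac{5d}{d+2}$ is equivalent to $(d-3)(d+1)(2k+d)\geq3d(d+2)$, which holds when $d\geq5$. In all dimensions,
\[
2-\tfrac1{d+1}<a_d<\min\big(d-1,\tfrac{4d}{d+2}\big).
\]
In particular, $b<d$.
\end{remark}

We decompose $\psi$ in momentum. Let $\varphi$ be a smooth radial nonincreasing function, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Let $\chi_1=\varphi$, and $\chi_P=\varphi(\cdot/P)-\varphi(2\cdot/P)$ for $P=2,4,8,\dots$ The letters $P,P',U,U',R$ denote such dyadic numbers. Set
\[
\psi_P=\chi_P(\opp)\psi,\qquad\rho_P=|\psi_P|^2,\qquad V_R=\chi_R(\opp)V .
\]
The operator $\chi_P(\opp)$ is the convolution with a kernel $k_P$ such that $\|k_P\|_{L^1}\lesssim1$ and $\||y|\,k_P\|_{L^1}\lesssim\hbar/P$. The function $\psi_P$ is $\Lambda$-bounded, and
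\begin{equation}\label{pauli}
\|\rho_P\|_{L^\infty}\leq\Lambda h^d\|k_P\|_{L^2}^2\lesssim P^d .
\end{equation}

For $P\geq16$, let $V^\flat=\sum_{R\leq P/8}V_R$, whose momenta are at most $P/4$. Then
$i\hbar\,\partial_t\psi_P=(\frac12|\opp|^2+V^\flat)\psi_P+F_P$, where
\begin{equation}\label{FP}
F_P=\sum_{P/4\leq P'\leq4P}[\chi_P(\opp),V^\flat]\,\psi_{P'}+\sum_{R\geq P/4}\chi_P(\opp)(V_R\psi).
\end{equation}
For an interval $I\subset J$, we define
\[
S_P(I)=\frac1P\int_I\!\int\rho_P\,|\nabla V^\flat|+\frac1\hbar\sup_{y\in\R^d}\int_I\!\int|\psi_P(x+y)|\,|F_P(x)|
\]
when $P\geq16$, and $S_P(I)=0$ when $P\leq8$. Finally we set
\[
\mu_P(I)=\sup_I\|\psi_P\|_{L^2}^2+S_P(I).
\]
The mass balance for $\psi_P$ gives, for $P\geq16$ and $t\in J$,
\begin{equation}\label{mass}
\mu_P([t_0,t])\leq\|\psi_P(t_0)\|_{L^2}^2+3\,S_P([t_0,t]).
\end{equation}
For $P\leq8$ we simply have $\mu_P\leq1$. The next lemma says that the flux $S_P$ decays faster in $P$ than the mass.

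\begin{lem}\label{lem:gain}
Let $n\geq2$. There are $\delta,C>0$, depending only on $d,b,\Lambda,n$, such that the following holds. If $k\in[2,n]$, $X\geq1$ and $\mu_P(J)\leq XP^{-k}$ for all $P$, then
\[
S_P(J)\leq C\,\eps(J)\,X^2P^{-k-\delta}\qquad\text{for all }P .
\]
\end{lem}

\begin{proof}
Since $S_P$ is subadditive and $\mu_P$ is monotone in the interval, we may assume that $J$ is one of the $I_j$. Let $\tau\leq1$ be its length. Norms below are taken on $J\times\R^d$.

\step{1. Space-time bound}
Let $P\geq16$. The momenta of $\psi_P$ and $F_P$ are at most $3P$. Hence $\opp\psi_P/P$ and $\opp F_P/P$ are convolutions of $\psi_P$ and $F_P$ with kernels that are bounded in $L^1$. We apply Theorem~\ref{th:CI} to $\psi_P$ with $\ell=P$. Then $\Xi_0\lesssim\mu_P$ and $\Xi_1\lesssim P\mu_P$, so that
\begin{equation}\label{str}
\|\rho_P\|_{L^{r_*}}^{r_*}\lesssim\tau^{\frac1{d+1}}\,P^{\frac d{d+1}}\,(XP^{-k})^{\frac{d+2}{d+1}} .
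\end{equation}
For $P\leq8$, the same bound follows from \eqref{pauli}.

\step{2. Bilinear bound}
Let
\[
\mathcal B(P,U)=\sup_{y\in\R^d}\int_J\iint\rho_P(t,x)\,w(x-x'+y)\,\rho_U(t,x')\dd x\dd x'\dd t .
\]
This quantity is symmetric in $P$ and $U$. We claim that, for some $\delta\in(0,1]$,
\begin{equation}\label{bil}
\mathcal B(P,U)\lesssim\tau^{\frac1{d+1}}X^2\,P^{1-k-\delta}\,U^{-\delta}\qquad\text{for all }P,U .
\end{equation}
The constant part of $w$ contributes at most $\tau X^2P^{-k}U^{-k}$. The other part contributes at most $\|\rho_P\|_{L^{q'}}\||x|^{-b}*\rho_U\|_{L^q}$, where we take
\[
q>q_0:=\frac{2k+d}3\geq r_*' .
\]
Since $q'\leq r_*$, we can interpolate between \eqref{str} and $\|\rho_P\|_{L^1}\leq\tau XP^{-k}$. We get
\[
\|\rho_P\|_{L^{q'}}^{q'}\lesssim\tau^{\frac1{d+1}}XP^{-k}\,(XP^{d-k})^{\frac{q'-1}3},
\]
and hence
\begin{equation}\label{test}
\|\rho_P\|_{L^{q'}}\lesssim\tau^{\frac1{(d+1)q'}}\,X\,P^{-k+q_0/q}.
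\end{equation}

Let $\mathcal M$ be the maximal function in $x$. Splitting the convolution at an optimal radius gives Hedberg's inequality
\[
|x|^{-b}*\rho_U\lesssim\|\rho_U(t)\|_{L^1_x}^{1-b/d}\,(\mathcal M\rho_U)^{b/d}.
\]
By \eqref{b}, we have $qb/d\geq r_*$. The maximal theorem, \eqref{pauli} and \eqref{str} therefore yield
\begin{align}
\big\||x|^{-b}*\rho_U\big\|_{L^q}^q
&\lesssim(XU^{-k})^{q(1-\frac bd)}\,U^{qb-dr_*}\,\|\rho_U\|_{L^{r_*}}^{r_*}\notag\\
&\lesssim\tau^{\frac1{d+1}}X^q\,U^{\gamma(q)},\label{field}
\end{align}
where
\[
\gamma(q)=q\Big(\frac{b(k+d)}d-k\Big)-\frac{(d+2)k+d(d+3)}{d+1}.
\]
The function $b_d$ in \eqref{ad} is defined precisely so that
\[
\gamma(q_0)=q_0\,\frac{k+d}d\,\big(b-b_d(k)\big),
\]
and this is negative by \eqref{b}. We choose $q-q_0>0$ small, uniformly for $k\in[2,n]$. Then $q_0/q\leq1-\delta$ and $\gamma(q)/q\leq-\delta$ for some $\delta>0$, and \eqref{bil} follows from \eqref{test} and \eqref{field}.

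\step{3. The source terms}
Write $Z=\kappa_j\tau^{1/(d+1)}X^2$. The Cauchy--Schwarz inequality gives $\rho\lesssim\sum_UU^{\delta/2}\rho_U$. Since $\nabla V^\flat$ is the convolution of $\nabla K_t*\rho$ with a kernel bounded in $L^1$, \eqref{bil} implies
\begin{equation}\label{low}
\sup_y\int_J\!\int\rho_{P'}(x+y)\,|\nabla V^\flat(x)|\lesssim ZP^{1-k-\delta}\qquad\text{for }P/4\leq P'\leq4P .
\end{equation}
This bounds the first term of $S_P$ by $CZP^{-k-\delta}$. Next,
\[
\big|[\chi_P(\opp),V^\flat]\psi_{P'}\big|(x)\leq\int_0^1\!\int|k_P(y)|\,|y|\,|\nabla V^\flat(x-\vartheta y)|\,|\psi_{P'}(x-y)|\dd y\dd\vartheta .
\]
The factor $|y|$ gains $\hbar/P$. By the Cauchy--Schwarz inequality and \eqref{low}, the commutators in \eqref{FP} also contribute at most $CZP^{-k-\delta}$ to $S_P$.

Now let $R\geq P/4$. The momenta of $V_R$ are at least $R/2$. Hence $V_R$ is $\hbar/R$ times the convolution of $\nabla V$ with a kernel bounded in $L^1$. In the expansion $\rho=\sum_{U,U'}\langle\psi_U,\psi_{U'}\rangle$, the terms with $U,U'\leq R/16$ do not contribute to $V_R$. So the contribution of $\chi_P(\opp)(V_R\psi)$ to $S_P$ is at most a constant times
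\[
\frac{\kappa_j}R\sum_{U\geq R/8}\,\sum_{P',U'}\,\sup_{y,y'}\int_J\iint|\psi_P(x+y)|\,|\psi_{P'}(x)|\,w(x-x'+y')\,|\psi_U(x')|\,|\psi_{U'}(x')| .
\]
We apply the Cauchy--Schwarz inequality, pairing $\psi_P$ with $\psi_{U'}$ and $\psi_{P'}$ with $\psi_U$. By the symmetry of $\mathcal B$, each integral is at most $\mathcal B(P,U')^{1/2}\mathcal B(U,P')^{1/2}$. By \eqref{bil}, the three sums converge, and the whole expression is at most
\[
CZ\,R^{-1}(PR)^{\frac{1-k-\delta}2}.
\]
Its sum over $R\geq P/4$ is at most $CZP^{-k-\delta}$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:short}}]
Let $X(t)=\max\big(1,\sup_PP^2\mu_P([t_0,t])\big)$. Since $\psi$ is regular, $P^2\mu_P\to0$ uniformly on $J$ as $P\to\infty$. So $X$ is finite and continuous. By \eqref{mass} and Lemma~\ref{lem:gain} with $k=n=2$,
\[
X(t)\leq X_0+C\eps(J)X(t)^2,\qquad X(t_0)\leq X_0:=C\,(1+M_2(t_0)).
\]
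If $4C\eps_0X_0<1$, continuity gives $X\leq2X_0$ on $J$.

Now fix $n$, and suppose that $\mu_P(J)\leq X_kP^{-k}$ for some $k\in[2,n]$ and $X_k\geq1$. By \eqref{mass} and Lemma~\ref{lem:gain},
\[
\mu_P(J)\lesssim(1+M_n(t_0))\,P^{-n}+X_k^2\,P^{-k-\delta}.
\]
So $k$ can be replaced by $\min(n,k+\delta)$. Starting from $k=2$, we reach $k=n$ in finitely many steps. One more application of the lemma gives $S_P(J)\lesssim X_n^2P^{-n-\delta}$. Therefore
\[
\sup_JM_n\lesssim\sum_PP^n\mu_P(J)\lesssim1+M_n(t_0)+X_n^2 .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:mom}}]
By \eqref{HLS}, the potential energy is at most $CM_2^{a/2}$ in absolute value. If $a<2$ or $K\geq0$, the conservation of energy therefore bounds $M_2$ on the whole interval of existence. Choose $b\geq a+1$ satisfying \eqref{b}, so that $|\nabla K|\leq\kappa w$. Proposition~\ref{prop:short} then applies on consecutive intervals of a fixed length. It bounds every $M_n$ on bounded time intervals, and in particular the solution is global.
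\end{proof}

\subsection{Boundedness of Eulerian moments}

We now assume the hypotheses of Theorem~\ref{th:disp}. They imply that $K\geq0$, so the solution is global and $M_2$ is bounded.

\subsubsection{Long time estimate}

\begin{prop}[Large time estimate]\label{prop:long}
We have $\sup_{0\leq s<1}\tilde M_2(s)\leq C$, where $C$ depends only on $d,a,a_1,\kappa,\Lambda$ and an upper bound for $M_2(0)+N_2(0)$.
\end{prop}

\begin{proof}
We apply the repulsive form of Theorem~\ref{th:CI} with $F=0$ and $\ell=1$. For $T\geq1$, it gives
\[
\int_0^T\!\!\int\rho^{r_*}\lesssim T^{\frac1{d+1}}\leq T^{\frac14}.
\]
Let $D(t)=\iint|x-y|^{-a_1}\rho(x)\rho(y)$. By \eqref{HLS}, $D\lesssim1$. By \eqref{HLS} and interpolation between $L^1$ and $L^{r_*}$, we also have $D\lesssim(\int\rho^{r_*})^c$ with $c=\frac{a_1(d+1)}{3d}>\frac12$. Hence $D\lesssim(\int\rho^{r_*})^{1/2}$, and
\begin{equation}\label{avg}
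\int_0^TD\dd t\lesssim T^{5/8}.
\end{equation}

Consider the energy in the lens variables,
\[
\mathcal E=\tilde M_2+\iint K_s(x-y)\,\tilde\rho(x)\tilde\rho(y)\geq\tilde M_2,
\]
as a function of $t$. It varies only through the time dependence of $K_s$. Thus, by \eqref{K1},
\[
\frac{\mathrm d\mathcal E}{\mathrm dt}=\lambda\iint(2K+z\cdot\nabla K)\big|_{z=x-y}\,\rho(x)\rho(y)\leq\kappa\,\lambda\,D .
\]
With \eqref{avg}, this shows that $\mathcal E/\lambda^2\lesssim\lambda^{-3/8}$. On the other hand, \eqref{HLS} applied to $\tilde\rho$ gives $D\lesssim(\mathcal E/\lambda^2)^{a_1/2}$. Therefore
\[
\frac{\mathrm d\mathcal E}{\mathrm dt}\lesssim\frac{\mathcal E}\lambda\Big(\frac{\mathcal E}{\lambda^2}\Big)^{\frac{a_1}2-1}\lesssim\lambda^{-1-\frac3{16}(a_1-2)}\,\mathcal E .
\]
The coefficient is integrable in $t$ because $a_1>2$, and Gronwall's lemma concludes the proof.
\end{proof}

\subsubsection{Global estimate}

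\begin{proof}[\textbf{Proof of Theorem~\ref{th:disp}}]
We apply Proposition~\ref{prop:short} to $\tilde\psi$ with $b=a+1$, which satisfies \eqref{b}. By Proposition~\ref{prop:long}, the same $\eps_0$ can be used at every starting time.

On $I_j=[1-2^{-j},1-2^{-j-1}]$, \eqref{Ks} allows us to take $\kappa_j\lesssim2^{j(2-a)}$. Since $a>2-\frac1{d+1}$, there is $j_0$ such that
\[
\sum_{j\geq j_0}\kappa_j|I_j|^{\frac1{d+1}}\leq C\sum_{j\geq j_0}2^{j(2-a-\frac1{d+1})}\leq\eps_0 .
\]
Thus $\eps([1-2^{-j_0},s])\leq\eps_0$ for all $s\in[1-2^{-j_0},1)$. The remaining interval $[0,1-2^{-j_0}]$ can be cut into a fixed number of intervals $J$ with $\eps(J)\leq\eps_0$. As $\tilde M_n(0)=\Tr(|\opp-x|^n\op^\init)$ is bounded by \eqref{mixed}, a fixed number of applications of Proposition~\ref{prop:short} gives
\begin{equation}\label{lensmom}
\sup_{0\leq s<1}\tilde M_n(s)\leq C .
\end{equation}

The second inequality in \eqref{mixed} now bounds $\tilde N_n$ on $[0,1)$. The first one, together with \eqref{lens1}, bounds $M_n$ and $L_n$. By \eqref{LTn}, $\tilde\rho$ is bounded in $L^r$ for $1\leq r\leq1+\frac nd$. The decay estimate follows from the identity $\|\rho(t)\|_{L^r}=\lambda^{-d/r'}\|\tilde\rho(s)\|_{L^r}$.

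Finally, fix $\hbar$ and use \eqref{lensmom} with $n$ large. Then $\|K_s*\tilde\rho\|_{L^\infty}\leq C\lambda^{2-a}$, which is integrable in $s$. So $\partial_s\tilde\psi\in L^1((0,1);L^2)$, and $\tilde\psi(s)$ converges in $L^2$ as $s\to1$. By \eqref{lens2}, $e^{it|\opp|^2/2\hbar}\psi(t)$ converges in $L^2$, which gives the existence of $\op^+$.
\end{proof}

\subsection{Application to the semiclassical limit}\label{sec:limit}

We follow the weak-strong method of Lafleche and Saffirio \cite{LS}, in the lens variables. The potential need not belong to $L^2_{\mathrm{loc}}$, so we remove its core and control it with \eqref{lensmom}. Recall that $2-a<\frac14$.

\begin{lem}\label{lem:ws}
Assume the hypotheses of Theorem~\ref{th:disp}. Let $\tilde f$ solve the \ref{Vlasov} equation with potential $K_s$ on $[0,s_1]$, where $s_1<1$, and suppose that $\tilde f(s)$ stays in a bounded subset $\mathcal C$ of $C_c^\infty(\R^{2d})$. Then $\Delta(s):=\Tr|\tilde\op(s)-\Op(\tilde f(s))|$ satisfies
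\[
\sup_{[0,s_1]}\Delta\leq C\,(\Delta(0)+\hbar),
\]
where $C$ depends only on $d,a,\kappa,\mathcal C$ and $\sup_s\|\tilde\rho(s)\|_{L^2}$.
\end{lem}

\begin{proof}
\step{1. Trace norm estimates}
Call a family of kernels $\mathcal G$ \emph{admissible} if, for all $\alpha$ and $N$,
\[
|(\hbar\partial_{x,y})^\alpha\mathcal G(x,y)|\leq C_{\alpha,N}\,\wt x^{-N}\wt{(x-y)/\hbar}^{-N}.
\]
The Weyl quantizations of a bounded family of Schwartz functions are admissible.

For $i\in\mathbb Z^d$, let $Q_i=\hbar(i+[0,1)^d)$. We multiply $\mathcal G$ by a smooth cutoff at scale $\hbar$ around $Q_i\times Q_j$ and expand it in a Fourier series. This writes $\mathbf 1_{Q_i}\mathcal G\mathbf 1_{Q_j}$ as $\sum_lc_l|u_l\rangle\langle u'_l|$, where
\[
|u_l|=\mathbf 1_{Q_i},\qquad|u'_l|=\mathbf 1_{Q_j},\qquad\sum_l|c_l|\lesssim\wt{\hbar i}^{-N}\wt{i-j}^{-N}.
\]
It follows that $\Tr|\mathcal G|\lesssim1$ and that, for any multiplication operator $W$,
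\begin{equation}\label{comm}
\Tr|[W,\mathcal G]|\lesssim\sum_{i,j}\wt{\hbar i}^{-N}\wt{i-j}^{-N}\,\hbar^{d/2}\inf_{c\in\R}\|W-c\|_{L^2(Q_i\cup Q_j)} .
\end{equation}
Taking $c=0$ and using the Cauchy--Schwarz inequality, we get $\Tr|[W,\mathcal G]|\lesssim\|W\|_{L^2}$.

\step{2. Splitting of the potential}
Let $\varrho=\hbar^{\max(1,2/(d-a))}$, $K^\flat=K_s\mathbf 1_{|x|\leq\varrho}$ and $K^\sharp=K_s-K^\flat$. Then $\|K^\flat\|_{L^1}\lesssim\lambda^{2-a}\hbar^2$. We claim that
\begin{equation}\label{commK}
\sup_z\Tr|[K^\sharp(\cdot-z),\mathcal G]|\lesssim\lambda^{2-a}\hbar .
\end{equation}

First consider the pairs $(i,j)$ with $|\hbar i-z|\geq C_d\,\hbar\wt{i-j}$. For these, the oscillation of $K^\sharp(\cdot-z)$ on $Q_i\cup Q_j$ is at most $C\lambda^{2-a}\hbar\wt{i-j}\,|\hbar i-z|^{-a-1}$. Since $a+1<d$, their total contribution to \eqref{comm} is at most $C\lambda^{2-a}\hbar$.

For each value of $i-j$, only $O(\wt{i-j}^d)$ pairs remain. It therefore suffices to check that
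\[
\big\||x|^{-a}\mathbf 1_{|x|>\varrho}\big\|_{L^2(Q)}\lesssim\hbar^{1-d/2}
\]
for every cube $Q$ of side $\hbar$. If $a\leq d-2$, then $\varrho=\hbar$ and the norm is at most $\hbar^{d/2-a}$. Otherwise, either $d=3$ and $\frac74<a<\frac95$, or $d=4$ and $2<a<\frac83$. In both cases the norm is at most $C\varrho^{d/2-a}=C\hbar^{-(2a-d)/(d-a)}$, and $\frac{2a-d}{d-a}\leq\frac d2-1$. This proves \eqref{commK}.

\step{3. Gronwall's lemma}
Let $V_f=K_s*\rho_{\tilde f}$ and $\mathcal G=\Op(\tilde f)$. We have
\[
i\hbar\,\partial_s(\tilde\op-\mathcal G)=[\tilde H,\tilde\op-\mathcal G]+[K_s*(\tilde\rho-\rho_{\tilde f}),\mathcal G]+\mathcal R,
\]
where $\mathcal R$ has the kernel
\[
\Big(V_f(x)-V_f(y)-(x-y)\cdot\nabla V_f\big(\tfrac{x+y}2\big)\Big)\,\mathcal G(x,y).
\]
All derivatives of $V_f$ are $O(\lambda^{2-a})$. By Taylor's formula, $\mathcal R$ is $\lambda^{2-a}\hbar^3$ times an admissible kernel.

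To estimate the second commutator, we split $K_s=K^\sharp+K^\flat$. For $K^\sharp$ we use \eqref{commK} and $\|\tilde\rho-\rho_{\tilde f}\|_{L^1}\leq\Delta$. For $K^\flat$ we use Step 1 and $\|K^\flat*(\tilde\rho-\rho_{\tilde f})\|_{L^2}\lesssim\lambda^{2-a}\hbar^2$. Conjugating by the unitary flow of $\tilde H$, we obtain
\[
\Delta(s)\leq\Delta(0)+C\int_0^s(1-s')^{a-2}\,\big(\Delta(s')+\hbar\big)\dd s' .
\]
The weight is integrable on $[0,1)$, and the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:vlasov}}]
Since $\nabla K\in L^1+L^\infty$, the usual iteration along characteristics gives a unique local solution in $C_c^\infty$. It can be continued as long as its support and $\|\nabla f\|_{L^\infty}$ stay bounded. Let $[0,s_*)$, with $s_*\leq1$, be its maximal interval in the lens time.

\step{1. The support}
Let $|z\rangle$ be the Gaussian coherent state centered at $z\in\R^{2d}$, and let
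\[
\op^\init_\hbar=\int f^\init(z)\,|z\rangle\langle z|\dd z .
\]
These operators are regular, their moments are bounded uniformly in $\hbar$, and $\|\op_\hbar^\init\|_{\mathcal L^\infty}\leq\|f^\init\|_{L^\infty}$. Their Weyl symbol is the convolution of $f^\init$ with a centered Gaussian of variance $\hbar/2$. So $\op_\hbar^\init-\Op(f^\init)$ is $\hbar$ times an admissible kernel, and its trace norm is $O(\hbar)$.

By Lemma~\ref{lem:ws}, for each $s<s_*$ and each $\phi\in C_c^\infty(\R^d)$,
\[
\Tr\big(\phi(\opp)\,\tilde\op_\hbar(s)\big)\longrightarrow\iint\phi(\xi)\,\tilde f(s,x,\xi)\dd x\dd\xi\qquad\text{as }\hbar\to0 .
\]
Hence \eqref{lensmom} shows that every velocity moment of $\tilde f$ is bounded on $[0,s_*)$. Since $\tilde f\leq\|f^\init\|_{L^\infty}$, the density $\rho_{\tilde f}$ is bounded in every $L^r$ with $r<\infty$. As $a+1<d$, it follows that $\|\tilde E\|_{L^\infty}\lesssim\lambda^{2-a}$, which is integrable in $s$. So the support of $\tilde f$ stays bounded, and $\rho_{\tilde f}$ is bounded in $L^\infty$.

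\step{2. The derivatives}
Let $Y(s)=3+\sup_{[0,s]}\|\nabla\tilde f\|_{L^\infty}$. By \eqref{K0},
\[
|\nabla K_s|+|x|\,|\nabla^2K_s|\leq\kappa\,\lambda\,|x|^{-a_0-1}.
\]
We split $\nabla K_s$ smoothly at $|x|\sim1/Y$, and differentiate the density in the inner part and the kernel in the outer part. Since $a_0\leq d-2$, this gives
\[
\|\nabla\tilde E\|_{L^\infty}\leq\Omega^2,\qquad\text{where }\Omega:=C\,(\lambda\log Y)^{1/2}.
\]
The function $\Omega$ is nondecreasing. For a variation $(\delta x,\delta\xi)$ of a characteristic, the quantity $|\delta x|+|\delta\xi|/\Omega$ therefore grows at a rate at most $\Omega$. The flow is symplectic, so its differential and the inverse of its differential have the same norm. Hence
\begin{equation}\label{Y}
Y(s)\lesssim\Omega(s)\exp\Big(\int_0^s\Omega\Big).
\end{equation}
We take logarithms and use $\int_0^1\lambda^{1/2}\dd s=2$. This gives
\[
\log Y\leq C+\tfrac12\log\lambda+C(\log Y)^{1/2},
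\]
so $\log Y\lesssim\log(2\lambda)$. Then $\int_0^{s_*}\Omega<\infty$, and \eqref{Y} gives $Y\lesssim(\lambda\log(2\lambda))^{1/2}$.

By \eqref{Ks}, we have $\|\nabla^m\tilde E\|_{L^\infty}\lesssim\lambda^{2-a}\|\tilde f\|_{C^m}$ for every $m$. For $m=1$, the right-hand side is at most $C\lambda^{3/4}(\log(2\lambda))^{1/2}$, which is integrable in $s$. So $Y$ is bounded. For $m\geq2$, we differentiate the equation $m$ times. If the $C^{m-1}$ norm is bounded, we obtain
\[
\|\tilde f(s)\|_{C^m}\lesssim1+\int_0^s(1+\lambda^{2-a})\,\|\tilde f\|_{C^m}.
\]
By induction, $\tilde f$ stays in a bounded subset of $C_c^\infty$. Thus $s_*=1$, and the equation shows that $\tilde f(s)$ converges in $C_c^\infty$ as $s\to1$. The statement follows from the identities
\[
\rho_f(t,x)=\lambda^{-d}\rho_{\tilde f}(s,x/\lambda),\qquad
f(t,x+t\xi,\xi)=\tilde f\big(s,(1-s)x+s\xi,\,\xi-x\big).\qedhere
\]
\end{proof}

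\begin{proof}[\textbf{Proof of Theorem~\ref{th:limit}}]
By the previous proof, $\tilde f(s)$ stays in a bounded subset of $C_c^\infty$ for all $s<1$. By \eqref{lensmom} and \eqref{LTn} with $n\geq d$, $\tilde\rho$ is bounded in $L^2$. So Lemma~\ref{lem:ws} holds with a constant independent of $s_1$. Conjugating by $\mathcal U_t$ gives the estimate on $\sup_{t\geq0}\Tr|\op(t)-\Op(f(t))|$.

Conjugation by $e^{it|\opp|^2/2\hbar}$ preserves the trace norm and maps $\Op(f(t))$ to the Weyl quantization of $f(t,x+t\xi,\xi)$. The latter converges in trace norm to $\Op(f^+)$, by Proposition~\ref{prop:vlasov} and Step 1 of Lemma~\ref{lem:ws}. Letting $t\to\infty$ gives the estimate on the scattering states.
\end{proof}

\end{document}
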